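\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cP{\mathcal{P}}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}

\title[Sign patterns in all short intervals]{Sign patterns of multiplicative functions in all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $k$ there is an explicit $\delta>0$ such that, for large $x$, each of the $2^k$ sign patterns of $(-1)^{\omega(n)}$ of length $k$ occurs in every interval $(x,x+x^{1-\delta}]$, and within that interval in every residue class of modulus at most $x^\delta$. The length may grow: all patterns of length $(\log\log x)^{1-o(1)}$, and exponentially many of length $(\log x)^c$, occur below $x$. We prove similar short interval results for the signs of Hecke eigenvalues and for runs of integers with equally many divisors. For the Liouville function we obtain sign changes, in the same polynomial ranges, on products of an odd number of linear forms. The proofs embed a randomly labelled arithmetic Kakeya configuration in the interval.
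\end{abstract}

\maketitle

\section{Introduction}

This paper is about finding a prescribed sign pattern of a multiplicative function inside a prescribed short interval or arithmetic progression. We write $\lambda$ for the Liouville function, $\omega(n)$ for the number of distinct prime factors of $n$, and $d(n)$ for the number of divisors of $n$. The function $(-1)^{\omega(n)}$ agrees with the Liouville and M\"obius functions on the squarefree integers.

\begin{definition}[Sign pattern]
Let $f\colon\N\to\R$ and $\epsilon\in\{-1,+1\}^k$. We say that $f$ has the \emph{sign pattern} $\epsilon$ at $n$ if $\sgn f(n+j)=\epsilon_j$ for $j=1,\dots,k$.
\end{definition}

The subject starts from the following conjecture \cite{chowla}.

\begin{conjecture}[Chowla]
For each $\epsilon\in\{-1,+1\}^k$, the integers at which $\lambda$ has the sign pattern $\epsilon$ have density $2^{-k}$.
\end{conjecture}

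Hildebrand \cite{hil} found all the patterns of length three infinitely often. Matom\"aki, Radziwi{\l}{\l} and Tao \cite{mrt}, using \cite{mr}, showed that they have positive lower density. They also introduced a graph in which two integers are adjacent when their difference is a prime dividing both. This graph underlies much of the later work, including Tao's logarithmic two-point theorem \cite{tao}, the treatment of length four by Tao and Ter\"av\"ainen \cite{tt}, and the recent two-point theorem with ordinary averages \cite{openai}. There is also a preprint \cite{voj} on correlations of all orders, which we know only through \cite{tian} and do not use. The earlier result closest to ours is the following one from \cite{tian}.

\begin{theorem}[Tian]\label{tian-thm}
Every sign pattern of $(-1)^{\omega(n)}$ occurs with positive lower density.
\end{theorem}

Density statements of this kind say nothing about a given interval of length $x^{1-\delta}$ near $x$, or about a given residue class of modulus $x^\delta$. The obstacle is that a walk in the graph replaces $n$ by an integer close to $np/p'$, with $p,p'$ small primes, and this leaves the interval or the class at the first step. For a single sign, polynomial ranges have been studied closely; see \cite{fr}, \cite{mt} for progressions. We know of no such result for patterns of arbitrary length, and our main theorem provides one. Throughout the paper $C$ is a sufficiently large absolute constant, and implied constants are absolute unless a dependence is indicated.

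\begin{theorem}[All patterns in all short intervals]\label{main}
Let $k\geq1$, $\delta:=(2k)^{-Ck}$ and $x\geq 2^{1/\delta}$. For every $q\leq x^\delta$, every integer $a$ and every $\epsilon\in\{-1,+1\}^k$, there is an integer
$$ n\in(x,x+x^{1-\delta}],\qquad n\equiv a\pmod q, $$
at which $(-1)^{\omega(n)}$ has the sign pattern $\epsilon$.
\end{theorem}

This follows from a lower bound that is polynomial in all the parameters except $k$. By a \emph{system of height at most $A$} we mean pairwise non-proportional linear forms $L_j(n)=a_jn+b_j$, $j=1,\dots,k$, with integer coefficients $1\leq a_j\leq A$ and $|b_j|\leq A$.

\begin{theorem}[Patterns along linear forms]\label{forms}
Let $L_1,\dots,L_k$ be a system of height at most $A$, and let $x\geq A$ and $1\leq H\leq x$. For every $\epsilon\in\{-1,+1\}^k$ there are at least
$$ \left\lfloor x\Bigl(\frac{H}{2Ax}\Bigr)^{K}\right\rfloor $$
integers $n\in(x,x+H]$ such that $(-1)^{\omega(L_j(n))}=\epsilon_j$ for all $j$. Here $K=2^{O(k^2)}$ in general, and $K=(2k)^{O(k)}$ for the systems $L_j(n)=qn+a+j$.
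\end{theorem}

The choice $x=H=(2A)^K$ gives an analogue of Linnik's theorem: each pattern appears at some $n\leq2(2A)^K$. The choice $H=x\to\infty$ gives the explicit lower bound $\exp(-(2k)^{O(k)})$ for the density in Theorem \ref{tian-thm}. The length of the pattern can also grow with $x$.

\begin{theorem}[Long patterns]\label{long}
Let $I:=(x,x+x\exp(-\sqrt{\log x})]$.
\begin{itemize}
\item[(i)] There is an absolute $c>0$ such that, for large $x$, every sign pattern of $(-1)^{\omega(n)}$ of length at most $c\log\log x/\log\log\log x$ occurs in $I$.
\item[(ii)] For each $0<\eps<1$ there is $c(\eps)>0$ such that, for $x$ large in terms of $\eps$ and $k\leq(\log x)^{c(\eps)}$, at least $(2-\eps)^k$ sign patterns of length $k$ occur in $I$.
\end{itemize}
\end{theorem}

Since $I$ contains fewer than $x$ integers, the range in (ii) is best possible apart from the value of $c(\eps)$.

The only feature of $(-1)^{\omega(n)}$ that matters for us is that it is multiplicative without being completely multiplicative. Call a prime $p$ \emph{defective} for a real-valued multiplicative function $f$ if
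$$ f(p^\alpha)f(p^\beta)f(p^{\alpha+\beta})<0\qquad\text{for some }\alpha,\beta\geq1. $$

\begin{theorem}[Real multiplicative functions]\label{real}
Let $f\colon\N\to\R$ be multiplicative, with infinitely many defective primes and with $\sum_{f(p)=0}1/p<\infty$. Let $k\geq1$, and suppose that
\begin{equation}\label{nonzero}
f(n_0+1)\cdots f(n_0+k)\neq0\qquad\text{for some }n_0\geq0.
\end{equation}
Put $\delta:=(2k)^{-Ck}$. If $x$ is large in terms of $f$ and $k$, then every sign pattern of $f$ of length $k$ occurs in $(x,x+x^{1-\delta}]$.
\end{theorem}

The exponent does not depend on $f$, and the defective primes may be arbitrarily sparse. Condition \eqref{nonzero} is clearly necessary.

\begin{corollary}[Hecke eigenvalues]\label{hecke}
The conclusion of Theorem \ref{real} holds for the Hecke eigenvalues of any holomorphic non-CM newform of weight at least two and trivial character, for every $k$ for which \eqref{nonzero} holds.
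\end{corollary}

For Ramanujan's function, Lehmer's conjecture predicts that \eqref{nonzero} holds for all $k$ with $n_0=0$.

The method also applies to functions with infinitely many values. Erd\H{o}s and Mirsky \cite{em} asked how long a run of consecutive integers up to $x$ can be if all its members have the same number of divisors. Heath-Brown \cite{hb} showed that there are infinitely many runs of length two; see \cite{ggpy}, \cite{eberhard} for refinements and \cite{spataru} for upper bounds.

\begin{theorem}[Equal divisor counts in all short intervals]\label{divisor}
Let $k\geq1$, $\delta:=\exp(-Ck\log^2(2k))$ and $x\geq2^{1/\delta}$. Then some $n\in(x,x+x^{1-\delta}]$ satisfies
$$ d(n+1)=\dots=d(n+k)\qquad\text{and}\qquad\omega(n+1)=\dots=\omega(n+k). $$
In particular, for large $x$ the interval $I$ of Theorem \ref{long} contains the start of such a run with $k\gg\log\log x/(\log\log\log x)^2$.
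\end{theorem}

For the Liouville function we prove less. Ter\"av\"ainen \cite{ter} showed that $\lambda$ takes both signs on any fixed product of non-proportional linear forms. When the number of forms is odd, we can find both signs in polynomial ranges.

\begin{theorem}[Liouville at an odd number of forms]\label{liouville}
Let $k$ be odd, let $L_1,\dots,L_k$ be a system of height at most $A$, and let $1\leq H\leq x$. If $(2Ax/H)^{C^k}\leq x$, then $\lambda(L_1(n)\cdots L_k(n))$ takes both signs for $n\in(x,x+H]$.
\end{theorem}

\begin{remark}
We do not prove Theorem \ref{main} for $\lambda$, which has no defective primes. Some such hypothesis is needed in Theorem \ref{real}: a multiplicative function that agrees with the non-trivial character modulo $3$ away from the multiples of $3$ never has three equal consecutive signs. To treat $\lambda$ one would need an input that distinguishes it from this example. We also do not prove equidistribution of the patterns in short intervals, and our exponents $\delta$ tend to zero with $1/k$.
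\end{remark}

Here is the idea of the proof. We construct many integers $n_e$ in the given interval, and pairwise coprime multipliers $D_e$, so that the products $D_e(n_e+j)$, $1\leq j\leq k$, take far fewer values than there are indices $e$. The sign at $n_e+j$ is determined by the sign at this product, the sign at $D_e$, and the common factor of $D_e$ and $n_e+j$. We know nothing about the signs at the products. However, we can prescribe the common factors by congruences, and each index $e$ thereby makes an independent guess at $k$ of the unknown signs. When the guesses sufficiently outnumber the unknowns, they can be chosen so that one of them is correct whatever the unknown signs may be.

Several of these ideas have earlier sources. Tian \cite{tian} reverses a single sign by dividing at a multiple of $p^2$, and the failure of complete multiplicativity at the prime $2$ was used for Hecke eigenvalues in \cite{mr-hecke}. The combination of overlapping pairs of consecutive integers with prescribed prime powers goes back to Heath-Brown \cite{hb}. Ruzsa \cite{ruzsa} and Green and Ruzsa \cite[Proposition 4.1]{gr} showed how small unions of progressions give intervals with few multiples of many primes. Our embedding and our quadratic configuration are adapted from \cite{gr}. The comparison of guesses with unknowns plays the part of the entropy decrement argument of \cite{tao}. That argument needs multipliers of many different sizes, whereas ours can be nearly equal, and this is what keeps the $n_e$ in one short interval.

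\section{A hypergraph colouring question}

Fix a system $L_1,\dots,L_k$ of height at most $A$.

\begin{definition}[Frame]
A \emph{frame} is a finite set of at least two pairs $e=(u_e,h_e)\in\Z^2$, called \emph{edges}, in which the $h_e$ are distinct. The \emph{vertices} of the edge $e$ are the $k$ pairs
$$ v(e,j):=(j,\,a_ju_e+b_jh_e),\qquad j=1,\dots,k. $$
We write $E$ for the number of edges, $V$ for the total number of distinct vertices, and $B:=\max_e\max(|u_e|,|h_e|)$.
\end{definition}

We want frames in which $V$ is much smaller than $E$.

\begin{lemma}[Existence of frames]\label{frames}\
\begin{itemize}
\item[(i)] For every system and every integer $R\geq2$ there is a frame with $E=R^k$, $V/E\leq k/R$ and $B\leq(RA)^k$.
\item[(ii)] For the system $L_j(n)=qn+a+j$ and every integer $s\geq1$ there is a frame with $E=(4k+1)^s$, $V/E\leq k(3/4)^s$ and $B\leq3AkE$.
\end{itemize}
\end{lemma}

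\begin{proof}
For (i), take the pairs
$$ (u,h)=\sum_{i=1}^k y_i(RA)^{i-1}(-b_i,a_i),\qquad y_1,\dots,y_k\in\{0,\dots,R-1\}. $$
The digits of $h$ in base $RA$ are the numbers $y_ia_i$, so the $R^k$ values of $h$ are distinct. The bound on $B$ is clear. The quantity $a_ju+b_jh$ does not depend on $y_j$, so $V\leq kR^{k-1}$.

For (ii), let $y_1,\dots,y_s$ run over the integers in $[-2k,2k]$, put
$$ u':=\sum_{i=1}^s y_i^2(4k+1)^{i-1},\qquad h':=\sum_{i=1}^s y_i(4k+1)^{i-1}, $$
and take $(u,h):=(u'-ah',qh')$. The $(4k+1)^s$ values of $h'$ are distinct. We have $|u'|\leq kE$, $|h'|\leq E$ and $|a|\leq A+1$, which gives the bound on $B$. Also
$$ qu+(a+j)h=q\sum_{i=1}^s(y_i^2+jy_i)(4k+1)^{i-1}. $$
The value of $y^2+jy$ is determined by $|2y+j|$, which lies in $[0,5k]$ and has the parity of $j$. It therefore takes at most $\frac52k+1\leq\frac34(4k+1)$ values. Hence for each $j$ there are at most $(3/4)^sE$ vertices $v(e,j)$.
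\end{proof}

A \emph{partial colouring} with $r$ colours is a map $c$ from some of the vertices to $\Z/r\Z$. If all the vertices of $e$ are coloured, we call $e$ \emph{coloured} and write $c(e):=(c(v(e,j)))_{j=1}^k$.

\begin{lemma}[One labelling for all colourings]\label{labels}
Let $\cA\subset(\Z/r\Z)^k$ satisfy
\begin{equation}\label{small}
|\cA|<r^k(r+1)^{-2V/E}.
\end{equation}
Then there are labels $\ell_e=(\ell_{e,1},\dots,\ell_{e,k})\in(\Z/r\Z)^k$ with the following property. Every partial colouring $c$ with at least $E/2$ coloured edges has a coloured edge $e$ with $c(e)-\ell_e\notin\cA$.
\end{lemma}

\begin{proof}
Choose the labels uniformly and independently. For a fixed $c$, the vectors $c(e)-\ell_e$ attached to the coloured edges are independent and uniform. They all lie in $\cA$ with probability at most $(|\cA|/r^k)^{E/2}$. There are $(r+1)^V$ partial colourings, so by \eqref{small} the total probability of failure is less than one.
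\end{proof}

Since $\exp(-y)\geq1-y$, condition \eqref{small} holds for every proper subset $\cA$ as soon as
\begin{equation}\label{proper}
\frac{2V}{E}\log(r+1)<r^{-k}.
\end{equation}
For $r=2$ it is enough that $V/E\leq2^{-k}/3$. This holds in Lemma \ref{frames}(i) with $R=3k2^k$. As $(3/4)^{10}<1/16$, it also holds in Lemma \ref{frames}(ii) with $s=10k$.

\section{Embedding a frame in a short interval}

Fix a frame. A positive integer $M$ is \emph{admissible} if it is divisible by each of the following non-zero integers:
\begin{itemize}
\item $k!$, the coefficients $a_j$, and $a_ib_j-a_jb_i$ for $i\neq j$;
\item $h_e-h_{e'}$ for distinct edges $e,e'$;
\item $\xi-\xi'$ for distinct vertices $(j,\xi)$, $(j,\xi')$ with the same $j$.
\end{itemize}
Multiplying these together, we see that the least admissible $M$ satisfies
\begin{equation}\label{msize}
M\leq(2AB)^{O(k^2E^2)}.
\end{equation}

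Let $x\geq A$ and $1\leq H\leq x$, let $M$ be admissible, and let $D$ be an integer with
\begin{equation}\label{dcond}
D\equiv1\pmod M,\qquad D\geq24MBx/H.
\end{equation}
For an edge $e$, a vertex $v=(j,\xi)$ and an integer $t$, define
$$ D_e:=D+Mh_e,\qquad n_e:=\frac{t+Mu_e}{D_e},\qquad N_v:=a_jt+b_jD+M\xi. $$
Then $D/2\leq D_e\leq2D$, and expanding the definitions gives the basic identity
\begin{equation}\label{identity}
D_eL_j(n_e)=N_{v(e,j)}.
\end{equation}
The variable $t$ will be taken from the interval
$$ J:=[D(x+H/3),\,D(x+2H/3)], $$
whose length $DH/3$ is at least $8x$.

\begin{lemma}[Embedding]\label{embed}\
\begin{itemize}
\item[(i)] The $D_e$ are pairwise coprime and coprime to $M$.
\item[(ii)] For each $e$, let $R_e$ be a positive integer all of whose prime factors divide $D_e$, and let $\nu_e$ be an integer. Let $n_0$ be an integer. The conditions
\begin{equation}\label{tcond}
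t\equiv n_0\ (\mathrm{mod}\ M),\qquad n_e\in\Z\text{ and }n_e\equiv\nu_e\ (\mathrm{mod}\ R_e)\text{ for all }e
\end{equation}
define exactly one residue class of $t$ modulo $Q:=M\prod_eD_eR_e$.
\item[(iii)] If $t\in J$, then $x<n_e<x+H$ for all $e$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $D_e$ is $1$ modulo $M$. A common prime factor of $D_e$ and $D_{e'}$ would divide $M(h_e-h_{e'})$, and hence $M$. This proves (i). The condition on $n_e$ in \eqref{tcond} says that $t\equiv D_e\nu_e-Mu_e\pmod{D_eR_e}$, so (ii) follows from (i) and the Chinese remainder theorem. For (iii), we have $0<t/D\leq2x$, and so
$$ \Bigl|n_e-\frac tD\Bigr|=\frac{M|u_e-h_et/D|}{D_e}\leq\frac{6MBx}{D}\leq\frac H4. \qedhere $$
\end{proof}

In particular, if $t\in J$ satisfies \eqref{tcond}, then all the $L_j(n_e)$ and $N_v$ are positive integers. In Sections \ref{real-sec} and \ref{divisor-sec} we shall sieve the $N_v$, and for this we need to know their fixed factors.

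\begin{lemma}[Fixed factors]\label{fixed}
Let $L_j(n)=n+j$, let $n_0\geq0$, and suppose that $M$ is divisible by $(n_0+j)^2$ for $j=1,\dots,k$. Suppose that every prime factor of $D_e$ divides $R_e$ to a higher power than it divides any of $\nu_e+1,\dots,\nu_e+k$. For a vertex $v=(j,\xi)$ put
\begin{equation}\label{gdef}
G_v:=(n_0+j)\prod_{e:\,v(e,j)=v}D_e\gcd(\nu_e+j,R_e).
\end{equation}
Then $Q/G_v$ is an integer divisible by every prime factor of $Q$, and for all $t$ satisfying \eqref{tcond} the quotient $N_v/G_v$ is an integer coprime to $Q$.
\end{lemma}

\begin{proof}
We check that each prime $p\mid Q$ divides $N_v$ and $G_v$ to the same power, and divides $Q$ to a higher power. If $p\mid M$, this holds because $N_v\equiv n_0+j\pmod M$ and $p$ divides $M$ to a higher power than it divides $n_0+j$. If $p\mid D_e$ and $v=v(e,j)$, it follows from \eqref{identity} and the hypothesis on $R_e$. Finally, suppose that $p\mid D_e$ and $v(e,j)=(j,\xi')$ with $\xi'\neq\xi$. Then $p$ divides $N_{v(e,j)}$. It does not divide $N_v-N_{v(e,j)}=M(\xi-\xi')$, since $M$ is admissible. So $p$ divides neither $N_v$ nor $G_v$.
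\end{proof}

Thus, on writing $t=t_0+Qy$, each $N_v/G_v$ becomes a linear form in $y$ with coprime coefficients and leading coefficient $Q/G_v$.

\section{The $(-1)^{\omega(n)}$ case}

Theorems \ref{main}, \ref{forms} and \ref{long} will all come from the next statement.

\begin{proposition}\label{key}
Consider a system of height at most $A$ and a frame for it. Let $x\geq A$ and $1\leq H\leq x$, and put $Y:=2ABx/H$. If $\cA\subset(\Z/2\Z)^k$ has fewer than $2^k9^{-V/E}$ elements, then there are at least
$$ \bigl\lfloor xY^{-(kE)^{O(1)}}\bigr\rfloor $$
integers $n\in(x,x+H]$ for which $(\omega(L_j(n))\bmod2)_{j=1}^k\notin\cA$.
\end{proposition}

\begin{proof}
Take labels $\ell_e$ from Lemma \ref{labels} with $r=2$, and let $M$ be the least admissible integer. Index the $kE$ smallest primes not dividing $M$ as $p_{e,j}$. By the Chinese remainder theorem there are integers $D$ satisfying \eqref{dcond} with $p_{e,j}\mid D_e$ for all $e,j$. Take the least one, and define $m_{e,j}\in\{0,1\}$ by
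$$ m_{e,j}\equiv\omega(D_e)-\ell_{e,j}\pmod2. $$

A prime $p\mid D_e$ does not divide $M$. Hence $p>k$, each $L_j$ has exactly one root modulo $p$, and these $k$ roots are distinct. Choose $\nu_e$ as follows. If $p=p_{e,j}$ and $m_{e,j}=1$, let $\nu_e$ be the root of $L_j$ modulo $p$. For every other prime $p\mid D_e$, let $\nu_e$ avoid all $k$ roots modulo $p$. Apply Lemma \ref{embed} with $R_e:=D_e$ and $n_0:=0$.

Let $t\in J$ satisfy \eqref{tcond}. Then $D_e$ and $L_j(n_e)$ have exactly $m_{e,j}$ prime factors in common, so \eqref{identity} gives
$$ \omega(L_j(n_e))=\omega(N_{v(e,j)})-\omega(D_e)+m_{e,j}\equiv\omega(N_{v(e,j)})-\ell_{e,j}\pmod2. $$
Colour each vertex $v$ by $\omega(N_v)\bmod2$. This colouring depends on the labels, which is harmless because Lemma \ref{labels} applies to every colouring. We obtain an edge $e$ for which $n_e$ has the required property.

It remains to count. By \eqref{msize} we have $M\leq Y^{(kE)^{O(1)}}$. The $p_{e,j}$ are among the first $kE+\omega(M)$ primes, so a bound of the same shape holds for their product, then for $D$, and then for $EQ=EM\prod_eD_e^2$. There are at least $\lfloor x/Q\rfloor$ choices of $t$, and the pair $(e,n_e)$ determines $t$. We therefore obtain at least $\lfloor x/Q\rfloor/E\geq\lfloor x/(EQ)\rfloor$ distinct integers.
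\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $\cA$ consist of all vectors except the one corresponding to $\epsilon$. Apply Proposition \ref{key} to one of the two frames specified after \eqref{proper}. The first has $E=2^{O(k^2)}$ and the second has $E=(2k)^{O(k)}$. In both cases $Y\leq(2Ax/H)^{O(k^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $0\leq a<q$. Apply Theorem \ref{forms} to the forms $qn+a+j$, with $A:=q+k$ and $H:=x^{1-\delta}/q$, and with $x':=(x-a)/q$ in place of $x$. Since $x^\delta\geq2$ and $C$ is large, we have $1\leq H\leq x'$ and $A\leq x^{1/2}\leq x'$. Moreover
$$ (2Ax'/H)^K\leq(4kx^{2\delta})^K\leq x^{(k+3)\delta K}\leq x^{1/2}\leq x'. $$
So at least one $n\in(x',x'+H]$ gives the required signs, and the pattern occurs at $qn+a\in(x,x+x^{1-\delta}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
For small $c$, the range in (i) gives $(2k)^{-Ck}\geq(\log x)^{-1/2}$, so Theorem \ref{main} applies. For (ii), choose $s=s(\eps)$ with $9^{-(3/4)^s}\geq1-\eps/2$, and take the frame of Lemma \ref{frames}(ii) for the forms $n+j$. It has $2^k9^{-V/E}\geq(2-\eps)^k$. In Proposition \ref{key} we have
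$$ (kE)^{O(1)}\log Y\leq(2k)^{O(s)}\sqrt{\log x}\leq\log x, $$
provided that $c(\eps)$ is small and $x$ is large. If the set $\cA$ of patterns occurring in $I$ had fewer than $(2-\eps)^k$ elements, the proposition would produce a pattern in $I$ outside $\cA$, which is absurd.
\end{proof}

\section{The real-valued case}\label{real-sec}

The new difficulty in Theorem \ref{real} is that $f$ may vanish at some $D_e$ or $N_v$. The following lemma, proved in Section \ref{sieve-sec}, lets us avoid this.

\begin{lemma}\label{avoid}
There is an absolute constant $0<c_0\leq1/4$ with the following property. Let $\cP$ be a set of primes with $\sum_{p\in\cP}1/p<\infty$, let $m\geq1$, and let the integers $w,T$ be large in terms of $\cP$ and $m$. Let $F_1,\dots,F_m$ be linear forms, each with coprime integer coefficients. Suppose that each leading coefficient lies in $[1,T^{c_0/m}]$ and is divisible by all primes up to $w$, and that $1\leq F_i(y)\leq T^{1+c_0/m}$ for $1\leq y\leq T$. Then for some integer $y\in[1,T]$, every $F_i(y)$ is squarefree and has no prime factor in $\cP$.
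\end{lemma}

\begin{proof}[Proof of Theorem \ref{real}]
Let $\cP:=\{p:f(p)=0\}$ and $H:=x^{1-\delta}$. Take the frame of Lemma \ref{frames}(ii) for the forms $n+j$, with $s=10k$. Since $C$ is large, $\delta\leq c_0/(16EV)$. Let $\cA$ consist of all vectors in $(\Z/2\Z)^k$ except the one corresponding to the desired pattern, and take labels from Lemma \ref{labels}.

Choose $w$ large enough for Lemma \ref{avoid} with both $m=E$ and $m=V$. Let $M$ be admissible and divisible by $w!$ and by every $(n_0+j)^2$. Choose distinct defective primes $p_{e,j}\nmid M$, with associated exponents $\alpha_{e,j},\beta_{e,j}$. None of these choices depends on $x$.

We first choose $D$. Impose the conditions
$$ D\equiv1\pmod M,\qquad D_e\equiv p_{e,j}^{\beta_{e,j}}\pmod{p_{e,j}^{\beta_{e,j}+1}}\quad\text{for all }e,j. $$
They define one residue class, to a modulus $Q_0\ll_{f,k}1$. On this class the $E$ quotients $D_e/\prod_jp_{e,j}^{\beta_{e,j}}$ are coprime to $Q_0$, by Lemma \ref{embed}(i). They are therefore linear forms with coprime coefficients, whose leading coefficients divide $Q_0$ and are multiples of $M$. Lemma \ref{avoid} with $T=\lfloor x^{2\delta}/Q_0\rfloor$ gives $D\in[x^{2\delta},2x^{2\delta}]$ in this class with $f(D_e)\neq0$ for all $e$. For large $x$, condition \eqref{dcond} holds.

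Next we choose $t$. Define $m_{e,j}\in\{0,1\}$ by $(-1)^{m_{e,j}}=(-1)^{\ell_{e,j}}\sgn f(D_e)$, and put $R_e:=D_e\prod_jp_{e,j}^{\alpha_{e,j}}$. Choose $\nu_e$ with
$$ \nu_e+j\equiv p_{e,j}^{\alpha_{e,j}}\pmod{p_{e,j}^{\alpha_{e,j}+1}}\qquad\text{whenever }m_{e,j}=1, $$
and with $\nu_e\equiv0$ modulo every other prime factor of $D_e$. All prime factors of $D_e$ exceed $k$. Hence Lemma \ref{fixed} applies, and $\gcd(\nu_e+j,R_e)=p_{e,j}^{m_{e,j}\alpha_{e,j}}$. From \eqref{gdef}, \eqref{nonzero} and the definition of a defective prime, we get $f(G_v)\neq0$ for every $v$.

For large $x$ we have $Q\leq x^{5E\delta}$. So $J$ contains $T\geq x^{1-5E\delta}\geq x^{1/2}$ consecutive members of the class \eqref{tcond}, and for these $N_v\leq x^{1+3\delta}\leq Tx^{8E\delta}$. As $x^{8E\delta}\leq T^{c_0/V}$, we may apply Lemma \ref{avoid} to the $V$ forms $N_v/G_v$. This gives $t\in J$ satisfying \eqref{tcond} with $f(N_v)\neq0$ for every $v$.

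If $m_{e,j}=0$, then $D_e$ and $n_e+j$ are coprime, and $f(N_{v(e,j)})=f(D_e)f(n_e+j)$. If $m_{e,j}=1$, then their only common prime factor is $p=p_{e,j}$, and with $\alpha=\alpha_{e,j}$, $\beta=\beta_{e,j}$ we have
$$ f(N_{v(e,j)})=f(D_e)f(n_e+j)\,\frac{f(p^{\alpha+\beta})}{f(p^\alpha)f(p^\beta)}, $$
where the fraction is negative. In both cases
$$ \sgn f(n_e+j)=(-1)^{\ell_{e,j}}\sgn f(N_{v(e,j)}). $$
Colour the vertices so that $(-1)^{c(v)}=\sgn f(N_v)$. By Lemma \ref{labels}, the desired pattern occurs at some $n_e$, and this lies in $(x,x+H]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hecke}]
Let $f$ be the sequence of normalised eigenvalues. Serre \cite{serre} proved that the number of $p\leq x$ with $f(p)=0$ is $\ll_f x/(\log x)^{1+c}$ for some $c>0$, so $\sum_{f(p)=0}1/p$ converges. By the Sato--Tate law \cite{bght}, infinitely many primes not dividing the level have $0<f(p)<1$. For these $f(p^2)=f(p)^2-1<0$, so they are defective with $\alpha=\beta=1$.
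\end{proof}

\section{The divisor function case}\label{divisor-sec}

Here the colour of a vertex will be the number of prime factors of $N_v$ outside its fixed factor. The number of colours has to be bounded in terms of $k$ alone, and has to grow slowly with the size of the frame. This is ensured by a second sieve lemma, also proved in Section \ref{sieve-sec}.

\begin{lemma}\label{few}
There is an absolute constant $C_1$ with the following property. Let $m\geq1$ and $T\geq\exp(C_1m^3)$ be integers. Let $F_1,\dots,F_m$ be linear forms, not necessarily distinct, each with coprime integer coefficients. Suppose that each leading coefficient is positive and divisible by all primes up to $2m$, and that $1\leq F_i(y)\leq T^{3/2}$ for $1\leq y\leq T$. Then for some integer $y\in[1,T]$, every $F_i(y)$ is squarefree and
$$ \sum_{i=1}^m\omega(F_i(y))\leq C_1m\log(2m). $$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{divisor}]
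Put $H:=x^{1-\delta}$. Let $r:=(2k)^{C_2}$ for a large absolute integer $C_2$. Take the frame of Lemma \ref{frames}(ii) for the forms $n+j$, with $s=10k\lceil\log r/\log2\rceil$. Then $V/E\leq kr^{-4k}$, so \eqref{proper} holds, and $k,r,V\leq E$. Also $\log E\ll C_2k\log^2(2k)$, so we can fix $C_2$ such that
\begin{equation}\label{rbig}
C_1k\log(2kE)<r/2.
\end{equation}
By taking $C$ large, we may assume that $1/\delta$ and $\log x$ exceed any fixed power of $E$. Take labels from Lemma \ref{labels} with $\cA:=(\Z/r\Z)^k\setminus\{0\}$, and regard the $\ell_{e,j}$ as integers in $[0,r)$.

\emph{Choice of $D$.} Let $M$ be the least admissible multiple of $(2kE)!$. Index the $krE$ smallest primes not dividing $M$ as $p_{e,j,i}$, where $1\leq i\leq r$. The conditions
$$ D\equiv1\pmod M,\qquad D_e\equiv p_{e,j,i}^2\pmod{p_{e,j,i}^3}\quad\text{for all }e,j,i $$
define one residue class, to a modulus $Q_0\leq\exp(E^{O(1)})$. Put $Z:=x^{1/(100E)}$. As in the previous section, the $E$ quotients $D_e/\prod_{j,i}p_{e,j,i}^2$ are linear forms on this class, with coprime coefficients and with leading coefficients divisible by $M$. Lemma \ref{few} with $T=\lfloor Z/Q_0\rfloor$ gives $D\in[Z,2Z]$ in the class such that
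\begin{equation}\label{omegad}
\Omega(D_e)\leq E^{O(1)}\qquad\text{for all }e,
\end{equation}
where $\Omega$ counts prime factors with multiplicity. Condition \eqref{dcond} holds.

\emph{Choice of the common factors.} Put $m_{e,j}:=r-\ell_{e,j}$, $R_e:=D_e^2$ and $n_0:=0$. Choose $\nu_e$ with
$$ \nu_e+j\equiv p_{e,j,i}^3\pmod{p_{e,j,i}^4}\qquad(1\leq j\leq k,\ 1\leq i\leq m_{e,j}), $$
and with $\nu_e\equiv0$ modulo every other prime factor of $D_e$. Then Lemma \ref{fixed} applies, and $Q\leq M(4Z)^{3E}\leq x^{1/20}$. If $t\in J$ satisfies \eqref{tcond}, then $D_e$ and $n_e+j$ share exactly $m_{e,j}$ primes. Each of these has exponent $2$ in $D_e$ and exponent $3$ in $n_e+j$. Since $d(p^2)d(p^3)=2d(p^5)$, the identity \eqref{identity} gives
\begin{equation}\label{transfer}
\begin{split}
\omega(n_e+j)&=\omega(N_{v(e,j)})+m_{e,j}-\omega(D_e),\\
d(n_e+j)&=2^{m_{e,j}}d(N_{v(e,j)})/d(D_e).
\end{split}
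\end{equation}

\emph{Equalising the fixed factors.} The \emph{signature} of a positive integer is the multiset of exponents in its prime factorisation. For each vertex $v$ we choose an integer $P_v$ whose signature is the union, with multiplicity, of the signatures of the $G_{v'}$ with $v'\neq v$. We require the $P_v$ to be pairwise coprime, coprime to $Q$, and coprime to all differences $N_{v'}-N_{v''}$ with $v'\neq v''$. The products $G_vP_v$ then all have the same signature.

The $P_v$ can be taken small. Indeed, the differences $N_{v'}-N_{v''}$ do not depend on $t$ and have absolute value at most $x$. They are non-zero: this is clear for two vertices with the same first coordinate, and otherwise follows from $N_{(j,\xi)}\equiv t+j\pmod M$. So $O(V^2\log x)$ primes are forbidden. By \eqref{gdef} and \eqref{omegad}, $\sum_v\Omega(P_v)\leq E^{O(1)}$. We may therefore use only primes up to $\log^4x$, and obtain
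$$ \prod_vP_v^2\leq(\log x)^{E^{O(1)}}\leq x^{1/100}. $$
In addition to \eqref{tcond}, impose $N_v\equiv P_v\pmod{P_v^2}$ for all $v$. Together these conditions define one class of $t$ modulo $Q':=Q\prod_vP_v^2$. On this class each
$$ F_v:=\frac{N_v}{G_vP_v} $$
is an integer coprime to $Q'$. It is thus a linear form with coprime coefficients, and its leading coefficient $Q'/(G_vP_v)$ is divisible by every prime up to $2kE$.

\emph{Choice of $t$.} The interval $J$ contains $T\geq x^{9/10}$ consecutive members of this class, and for these $F_v\leq N_v\leq x^{11/10}\leq T^{3/2}$. Apply Lemma \ref{few} to the $kE$ forms $F_{v(e,j)}$. By \eqref{rbig}, we find $t$ for which every $F_v$ is squarefree and
$$ \sum_e\sum_{j=1}^k\omega(F_{v(e,j)})<rE/2. $$
Give $v$ the colour $\omega(F_v)$ if this is less than $r$, and leave it uncoloured otherwise. At least half of the edges are coloured. By the choice of labels, some edge $e$ has $\omega(F_{v(e,j)})=\ell_{e,j}$ for all $j$. Let $\omega_0$ and $d_0$ be the common values of $\omega(G_vP_v)$ and $d(G_vP_v)$. Then \eqref{transfer} becomes
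$$ \omega(n_e+j)=\omega_0+r-\omega(D_e),\qquad d(n_e+j)=2^rd_0/d(D_e). $$
Neither expression depends on $j$, and $n_e\in(x,x+H]$. The last assertion of the theorem follows by choosing $k$ so that $\delta\geq(\log x)^{-1/2}$.
\end{proof}

\section{The Liouville case}

Common factors have no effect on $\lambda$, so the labels are no longer available. Instead we use a cube in which every vertex lies on an even number of edges. This transfers information from the short interval to the multipliers.

\begin{proof}[Proof of Theorem \ref{liouville}]
Suppose that $\lambda(L_1(n)\cdots L_k(n))$ is constant on $(x,x+H]$. Put $P:=a_1\cdots a_k$, and take the frame
$$ (u,h)=\sum_{i=1}^ky_i2^{i-1}\frac{P}{a_i}(-b_i,a_i),\qquad y_1,\dots,y_k\in\{0,1\}. $$
It has $E=2^k$ and $B\leq(2A)^k$, and $h$ runs over $0,P,\dots,(E-1)P$. Changing $y_j$ does not change the $j$th vertex of an edge, so $\prod_{e,j}N_{v(e,j)}$ is a perfect square.

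Let $M$ be the least admissible integer, and put
$$ D_-:=\lceil24MBx/H\rceil,\qquad D_+:=\tfrac12(x/M)^{1/E}. $$
Let $D\equiv1\pmod M$ lie in $[D_-,D_+]$. Apply Lemma \ref{embed} with all $R_e=1$. Then $Q\leq M(2D)^E\leq x$, so some $t\in J$ makes every $n_e$ an integer in $(x,x+H]$. Multiply \eqref{identity} over all $e,j$ and apply $\lambda$. The $E$ values $\lambda(L_1(n_e)\cdots L_k(n_e))$ are equal, $E$ is even, and $k$ is odd. Hence
$$ \prod_{i=0}^{E-1}\lambda(D+iMP)=1. $$
Comparing this relation at $D$ and at $D+MP$, we see that $\lambda$ is constant on the integers in $[D_-,D_+]$ that are congruent to $1$ modulo $EMP$.

By Linnik's theorem \cite{linnik} there is a prime $p\equiv1\pmod{EMPD_-}$ with $p\leq(EMPD_-)^{O(1)}$. Certainly $p>D_-$. By \eqref{msize},
$$ M(2p^2)^E\leq(2Ax/H)^{2^{O(k)}}\leq x, $$
so $p^2\leq D_+$. It follows that $\lambda(p)=\lambda(p^2)$, a contradiction.
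\end{proof}

\section{Two sieve results}\label{sieve-sec}

It remains to prove Lemmas \ref{avoid} and \ref{few}. In both, a form $F_i$ has no root modulo a prime dividing its leading coefficient, and exactly one root modulo each power of any other prime.

\begin{proof}[Proof of Lemma \ref{avoid}]
Fix $i$. The number of $y\leq T$ for which some prime $p\leq T$ has either $p^2\mid F_i(y)$, or $p\in\cP$ and $p\mid F_i(y)$, is at most
$$ \sum_{w<p\leq T}\Bigl(\frac T{p^2}+1\Bigr)+\sum_{p\in\cP,\ p>w}\frac{2T}p\leq\frac T{3m}, $$
when $w$ and $T$ are large.

If $F_i(y)$ has a prime factor exceeding $T$, then its other prime factors are at most $T^{c_0/m}$. So $F_i(y)$ has no prime factor in $(T^{c_0/m},T^{1/2}]$. These primes do not divide the leading coefficient, and each therefore excludes one residue class of $y$. By the upper bound sieve \cite[Theorem 2.2]{hr}, the number of such $y$ is
$$ \ll T\prod_{T^{c_0/m}<p\leq T^{1/2}}\Bigl(1-\frac1p\Bigr)\ll\frac{c_0T}m. $$
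This is at most $T/(3m)$ if $c_0$ is small. Summing over $i$, at most $2T/3$ values of $y$ are excluded.
\end{proof}

For the second lemma we use the fundamental lemma of the sieve with its dependence on the dimension \cite[Lemma 6.8 and Theorem 6.9]{fi}. It reads as follows. Suppose that $\rho(p)<p$ residue classes are removed from a finite set of integers for each prime $p<z$, and extend $\rho$ multiplicatively. For squarefree $b$ composed of these primes, write the number of elements lying in a removed class for every $p\mid b$ as $X\rho(b)/b+r_b$. Suppose that, for some $K_0>1$,
$$ \prod_{w\leq p<w'}\Bigl(1-\frac{\rho(p)}p\Bigr)^{-1}\leq K_0\Bigl(\frac{\log w'}{\log w}\Bigr)^\kappa\qquad(2\leq w<w'\leq z). $$
Put $\Pi:=\prod_{p<z}(1-\rho(p)/p)$. Then for $\sigma\geq9\kappa+1$, the number of surviving elements differs from $X\Pi$ by at most
\begin{equation}\label{fundamental}
\exp(9\kappa-\sigma)K_0^{10}X\Pi+\sum_{b\leq z^\sigma}|r_b|.
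\end{equation}

\begin{proof}[Proof of Lemma \ref{few}]
Let $\rho(p)$ be the number of roots of $F_1\cdots F_m$ modulo $p$. Then $\rho(p)\leq m$, and $\rho(p)=0$ for $p\leq2m$. Hence $(1-\rho(p)/p)^{-1}\leq\exp(2m/p)$, and by Mertens' theorem we may take $\kappa=2m$ and $K_0=\exp(O(m))$. Choose $\sigma\asymp m$ with $\sigma\geq9\kappa+1$ and $\exp(9\kappa-\sigma)K_0^{10}\leq1/2$, and put $z:=T^{1/(4\sigma)}$. Since $\log T\geq C_1m^3$ with $C_1$ large, we have
\begin{equation}\label{pibig}
\Pi\geq(\log T)^{-3m}\geq24m/z\geq24mT^{-1/4}.
\end{equation}

Let $S$ be the set of integers $y\in[1,T]$ for which no $F_i(y)$ has a prime factor below $z$. We apply \eqref{fundamental} to the integers in $[1,T]$, with $X=T$. We also apply it to those in one residue class modulo a prime $p\in[z,T^{1/4}]$, with $X=T/p$. In both cases $|r_b|\leq\rho(b)\leq b$, so the remainders total at most $T^{1/2}$. Using \eqref{pibig}, we obtain
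$$ |S|\geq T\Pi/3,\qquad|\{y\in S:p\mid F_i(y)\}|\leq2T\Pi/p\leq6|S|/p. $$
Each $F_i(y)$ has at most five prime factors above $T^{1/4}$. So the mean of $\omega(F_i(y))$ over $S$ is at most
$$ 5+\sum_{z\leq p\leq T^{1/4}}\frac6p\ll\log(2m). $$

The number of $y\in S$ for which some $F_i(y)$ is not squarefree is at most
$$ m\sum_{z\leq p\leq T^{3/4}}\Bigl(\frac T{p^2}+1\Bigr)\leq\frac{3mT}z\leq\frac{|S|}2, $$
again by \eqref{pibig}. On the remaining elements of $S$ the mean of $\sum_i\omega(F_i(y))$ is $O(m\log(2m))$, with an implied constant independent of $C_1$. One of these elements has the required properties.
\end{proof}

\end{document}
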